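\documentclass[11pt,onecolumn]{IEEEtran}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\def\Sep{\mathrm{Sep}}
\def\K{\mathcal{K}}
\def\Pc{\mathcal{P}}

\begin{document}

\title{Binary Words with Superlogarithmic Separation Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct two distinct binary words of the same length, at most
$\exp((1+o(1))k/\ln k)$, that no deterministic automaton with $k$
states can tell apart. It follows that separating two words of length
$n$ can require $(1-o(1))\ln n\ln\ln n$ states, so a logarithmic
number of states does not always suffice. The words are patterned on
the Prouhet-Thue-Morse sequence. Each doubling of the pattern defeats
a new family of permutation automata, while the families defeated
earlier stay defeated. We extend the construction to arbitrary automata
by a substitution of length $\exp(O(\sqrt{k}\ln^{3/2}k))$, under which
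every $k$-state automaton acts by permutations.
\end{abstract}

\section{Introduction}

Telling two given inputs apart is among the simplest tasks that a
finite memory can be asked to perform. The separating words problem of
Goral\v{c}\'{\i}k and Koubek \cite{GK} asks how much memory it takes.
Let $\Sep(n)$ be the least number such that, for any two distinct binary
words of length at most $n$, some deterministic finite automaton with at
most $\Sep(n)$ states accepts exactly one of them. The problem is to find
the growth of $\Sep(n)$. An account of it is given by Demaine
\textit{et al.} \cite{DESW}.

Most of the progress has been on upper bounds. Goral\v{c}\'{\i}k and
Koubek proved that $\Sep(n)=o(n)$. Robson \cite{Robson89} obtained
$O(n^{2/5}\ln^{3/5}n)$, and Chase \cite{Chase} obtained
$O(n^{1/3}\ln^{7}n)$. For permutation automata, in which every letter
permutes the states, Robson \cite{Robson96} showed that $O(\sqrt n)$
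states suffice for words of equal length.

A lower bound amounts to a short identity of the semigroup $T_k$ of all
maps on $k$ points. The classical identity uses the exponent
$\mathrm{lcm}(1,\ldots,k)$ and gives $\Sep(n)\ge(1-o(1))\ln n$. Bulatov,
Karpova, Shur, and Startsev \cite{BKSS} found identities of $T_k$ that
are shorter for infinitely many $k$, without changing this asymptotic
bound. For the symmetric group $S_k$ they found positive identities of
length $\exp((2/3+o(1))k)$, which give $(3/2-o(1))\ln n$ for permutation
automata. These are the best lower bounds known to us. They leave open
whether $O(\log n)$ states always suffice, even for permutation automata.

Two obstacles stand in the way. First, the short laws of $S_k$ known in
group theory, such as the quasipolynomial laws of Kozma and Thom
\cite{KT}, use inverse letters. An input word has no inverse letters,
and a power of a letter that inverts it in all of $S_k$ has length
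$\exp((1+o(1))k)$. Second, the letters of a general automaton are not
invertible at all. The usual way of passing to a subgroup of $T_k$ may
lengthen the words by a constant factor for each state that is lost,
and so it also has exponential cost.

In this paper we overcome both obstacles and prove that
\begin{equation}\label{eq:main}
\Sep(n)\ \ge\ (1-o(1))\,\ln n\,\ln\ln n .
\end{equation}
The idea comes from the radar pulse trains of Pezeshki, Calderbank,
Moran, and Howard \cite{PCMH}. They arrange two complementary waveforms
according to the Prouhet-Thue-Morse sequence, so that each doubling of
the train cancels the sidelobes in one more Taylor coefficient of the
ambiguity function and preserves the earlier cancellations. We use the
same arrangement with possible orders of a permutation in place of
Taylor coefficients. Each doubling makes two words agree on all
permutations whose order divides one more exponent, and $o(k/\ln k)$
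exponents of moderate size cover the whole of $S_k$. We then show that a
suitable substitution reduces arbitrary automata to permutation automata
at a much smaller cost.

Several ingredients have precedents. Thue-Morse words with spacers are
the nilpotent identities of Mal'cev \cite{Malcev} and of Neumann and
Taylor \cite{NT}. The use of the conjugates $xy$ and $yx$, with the orders
in $S_k$ shared between two exponents, is from \cite{BKSS}. The recursion
that lowers the rank is that of Sauer and Stone \cite{SS}, and assigning
weights to sets of states that merge goes back to Friedman
\cite{Friedman}. Our contributions are the choice of spacers, the
covering by many exponents, and the proof that the rank recursion stops
early for suitably chosen test words.

\section{Separating Words}

Words are over the alphabet $\{x,y\}$ unless stated otherwise. An
automaton consists of a set $Q$ of states and a map $Q\to Q$ for each
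letter. Words act on the right: $sw$ is the state reached from $s$ on
reading $w$. The \textit{image} of $w$ is $Qw$, and its \textit{rank} is
$|Qw|$. The \textit{fibres} of $w$ are the nonempty sets
$\{s:sw=s'\}$. They partition $Q$, and their number equals the rank.

\textbf{Definition 1:} Two distinct words $u,v$ form an \textit{identity
of $T_k$} if $su=sv$ for every state $s$ of every $k$-state automaton.
They form an \textit{identity of $S_k$} if this holds whenever both
letters act as permutations.

Unused states can always be added, so an identity for $k$ states also
holds for fewer states. Hence an identity of $T_k$ whose two words have
length at most $n$ gives $\Sep(n)>k$. Throughout, $p$ denotes a prime,
all implied constants are absolute, and $o(1)$ refers to $k\to\infty$ or
$n\to\infty$.

\subsection{Identities from a Single Exponent}

After $k$ repetitions of a letter every state has reached a cycle, whose
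length is at most $k$. Therefore
\[
x^{k}\quad\text{and}\quad x^{k+\mathrm{lcm}(1,\ldots,k)}
\]
form an identity of $T_k$. By the prime number theorem its length is
$\exp((1+o(1))k)$.

\subsection{Effect of Large Primes}

Nearly all of this length is due to large primes, although any one map
involves only a few of them. For $k\ge9$ and $\sqrt k\le b\le k$, put
\begin{equation}
E(b)=\prod_{p\le b}p^{\lfloor\log_p k\rfloor}.
\end{equation}

\textbf{Lemma 1.} We have $k\le E(b)\le\exp(O(b))$. If $f$ is any map of
a $k$-element set to itself, then $f^{E(b)}$ permutes its image, and each
of its cycles has length $1$ or a prime length greater than $b$.

\textit{Proof:} The factors with $p=2$ and $p=3$ already have product
at least $k$. There are $O(b/\ln b)$ primes up to $b$, each contributes a
factor at most $k$, and $\ln k\le2\ln b$. This gives the upper bound.

Since $E(b)\ge k$, the image of $f^{E(b)}$ is the union of the cycles of
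$f$. A cycle of length $\ell\le k$ splits into cycles of length
$\ell/\gcd(\ell,E(b))$. This number has only prime factors greater than
$b\ge\sqrt k$, and it is at most $k$, so it is $1$ or a prime. $\square$

\section{Short Identities for Permutation Automata}\label{sc:perm}

In this section we first work with two auxiliary letters $\alpha,\beta$,
which stand for elements of a group. We say that a pair of words in
$\alpha,\beta$ \textit{handles the exponent $a$} if the two words have
the same value, in every group, whenever $\alpha^a=\beta^a=1$. We want
one short pair of distinct words that handles a whole list of exponents.

\subsection{The Requirement that One Exponent Be Handled}

Let $c_1$ be a positive power of $\alpha$ that inverts $\alpha$ when
$\alpha^{a_1}=1$, and put
\begin{equation}
u_1=\alpha\,c_1\,\beta,\qquad v_1=\beta\,c_1\,\alpha .
\end{equation}
If $\alpha^{a_1}=1$, then both words have the value $\beta$. So this pair
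handles $a_1$.

\subsection{The Requirement that Two Exponents Be Handled}

To handle $a_2$ as well, let $c_2$ be a word that inverts $u_1$ when
$\alpha^{a_2}=\beta^{a_2}=1$, and put
\begin{equation}
u_2=u_1\,c_2\,v_1,\qquad v_2=v_1\,c_2\,u_1 .
\end{equation}
For the exponent $a_2$, both words have the value of $v_1$. For the
exponent $a_1$, the words $u_1$ and $v_1$ have the same value, so $u_2$
and $v_2$ agree whatever $c_2$ is. We can obtain $c_2$ by inverting $u_1$
one power at a time and reducing each exponent modulo $a_2$. The product
$a_1a_2$ then never appears.

\subsection{The Requirement that $a_1$ Through $a_m$ Be Handled}

The same step can be repeated.

\textbf{Definition 2:} Given positive integers $a_1,\ldots,a_m$, let
$a=\max_i a_i$. A \textit{block} is a word $\alpha^e$ or $\beta^e$ with
$1\le e\le a$. We define lists of blocks by $u_0=\alpha$, $v_0=\beta$, and
\begin{equation}\label{eq:TM}
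u_i=u_{i-1}\,c_i\,v_{i-1},\qquad v_i=v_{i-1}\,c_i\,u_{i-1},
\qquad 1\le i\le m .
\end{equation}
The \textit{spacer} $c_i$ is obtained by reversing the list $u_{i-1}$ and
replacing each exponent $e$ by the integer $e'\in\{1,\ldots,a_i\}$ with
$e+e'\equiv0\pmod{a_i}$. Adjacent blocks are not merged.

If the spacers are deleted, $u_m$ becomes the Prouhet-Thue-Morse word
$\alpha\beta\beta\alpha\beta\alpha\alpha\beta\cdots$ of length $2^m$,
and $v_m$ becomes its complement.

\textbf{Lemma 2.} For $m\ge1$ the words $u_m$ and $v_m$ are distinct,
contain each letter equally often, and have length at most $3^ma$. They
handle each of $a_1,\ldots,a_m$.

\textit{Proof:} The word $u_m$ begins with $\alpha$ and $v_m$ begins with
$\beta$. By \eqref{eq:TM} they are rearrangements of each other, and by
induction each is a list of $3^m$ blocks.

Suppose that $\alpha^{a_i}=\beta^{a_i}=1$ in some group. Then the value
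of $c_i$ is the inverse of the value of $u_{i-1}$, so $u_i$ and $v_i$
both have the value of $v_{i-1}$. Once the two words have equal values,
\eqref{eq:TM} preserves the equality at every later step. $\square$

It remains to find a short list of exponents for $S_k$.

\textbf{Lemma 3.} There are $m=O(k/\ln^3k)$ positive integers
$a_1,\ldots,a_m$, each at most $\exp((1+o(1))k/\ln k)$, such that the
order of every element of $S_k$ divides at least one of them.

\textit{Proof:} Let $k$ be large, and put $L=\ln k$ and $b=k/L^2$. Let
$\Pc$ be the family of all sets of primes in $(b,k]$ whose sum is at most
$k$. For $g\in S_k$, let $P$ be the set of lengths of the nontrivial
cycles of $g^{E(b)}$. By Lemma 1, $P\in\Pc$, and the order of $g$ divides
$E(b)\prod_{p\in P}p$.

For a set $P$ of primes write $\sigma(P)=\sum_{p\in P}\ln p$. Every
$P\in\Pc$ has at most $L^2$ elements. Thus
\begin{equation}
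\sigma(P)\le L^3,\qquad |\Pc|\le(k+1)^{L^2}\le e^{2L^3}.
\end{equation}

Let $\lambda=(L-7\ln L)/k$. With $\vartheta(t)=\sum_{p\le t}\ln p$, the
prime number theorem $\vartheta(t)\sim t$ gives
\begin{equation}
\Lambda:=\sum_p e^{-\lambda p}\ln p
=\lambda\int_0^\infty\vartheta(t)e^{-\lambda t}\,dt
=\frac{1+o(1)}{\lambda}=(1+o(1))\frac kL .
\end{equation}
Form a random set $Z$ by including each prime $p\in(b,k]$ independently
with probability $e^{-\lambda p}$. Call $Z$ \textit{small} if
$\sigma(Z)\le(1+1/L)\Lambda+L^3$.

Fix $P\in\Pc$. The event $P\subseteq Z$ has probability at least
$e^{-\lambda k}=L^7/k$. The event
$\sigma(Z\setminus P)\le(1+1/L)\Lambda$ is independent of it, and has
probability at least $1/(L+1)$ by Markov's inequality. So $Z$ is small
and contains $P$ with probability at least $L^6/(2k)$.

Now draw $\lceil6k/L^3\rceil$ independent copies of $Z$. The probability
that no small copy contains $P$ is at most $e^{-3L^3}$. By the union bound
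over $\Pc$, there is an outcome in which every $P\in\Pc$ lies in a small
copy. Let $Z_1,\ldots,Z_m$ be the small copies in this outcome, and put
$a_i=E(b)\prod_{p\in Z_i}p$. Every order divides some $a_i$, and
\[
\ln a_i\le O(k/L^2)+(1+1/L)\Lambda+L^3=(1+o(1))k/L .\qquad\square
\]

We can now state the result for permutation automata.

\textbf{Theorem 1.} The group $S_k$ has an identity whose two words
contain each letter equally often and have length at most
$\exp((1+o(1))k/\ln k)$.

\textit{Proof:} Apply Lemma 2 to the exponents of Lemma 3, and substitute
$\alpha=xy$ and $\beta=yx$. The resulting words begin with different
letters and contain each letter equally often. Their length is at most
$2\cdot3^m\max_ia_i=\exp((1+o(1))k/\ln k)$.

If $x$ and $y$ are permutations, then $xy$ and $yx$ are conjugate and have
the same order. This order divides some $a_i$, so the two words have the
same value. $\square$

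\section{Short Identities for Arbitrary Automata}\label{sc:gen}

The words of Theorem 1 are separated by the three-state automaton that
remembers the first letter. To deal with such automata, we look for
words $W,G,H$, depending only on $k$, such that $G$ and $H$ permute the
image of $W$ in every $k$-state automaton. We can then read $W$ first and
use $G$ and $H$ as the letters of Theorem 1.

In this section $k$ is large. We fix an arbitrary automaton with $|Q|=k$
for the analysis, but none of the words depends on it.

\subsection{The Requirement that Test Words Permute an Image}

Given a word $W_0$ and a list of \textit{test words} $t_1,\ldots,t_T$,
define, as in \cite{SS},
\begin{equation}\label{eq:rec}
W_{i+1}=W_i\,t_1\,W_i\,t_2\,W_i\cdots t_T\,W_i .
\end{equation}
Let $I_i$ be the image of $W_i$ and let $\K_i$ be its set of fibres. Put
\begin{equation}
\rho_i=|I_i|=|\K_i|,\qquad D_i=\rho_i-\rho_{i+1}.
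\end{equation}
We call $D_i$ the \textit{drop} in round $i$.

\textbf{Lemma 4.} The following hold for every $i\ge0$.
\begin{enumerate}
\item $I_{i+1}\subseteq I_i$, and every member of $\K_{i+1}$ is a union of
members of $\K_i$.
\item For every test word $t$, the set $I_it$ misses at most $D_i$ members
of $\K_i$.
\item If $D_i=0$, then $tW_i$ permutes $I_i$ for every test word $t$, and
$D_{i+1}=0$.
\end{enumerate}

\textit{Proof:} The first statement holds because $W_{i+1}$ ends and
begins with $W_i$.

The number of fibres of $W_i$ that meet $I_it$ is the rank of $W_itW_i$.
This word is a factor of $W_{i+1}$, so its rank is at least $\rho_{i+1}$.
This proves the second statement.

If $D_i=0$, then $I_it$ meets every fibre of $W_i$, so $tW_i$ maps $I_i$
onto $I_i$. By the first statement $W_{i+1}$ has the same image and fibres
as $W_i$. Hence every $tW_{i+1}$ permutes $I_{i+1}$, and by \eqref{eq:rec}
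the image of $W_{i+2}$ is $I_{i+1}$. $\square$

The drop is zero after at most $k$ rounds, but $k$ rounds would make the
words too long. We need test words for which it reaches zero much sooner.

\subsection{The Requirement that the States Fall into Few Types}

Put $b=\sqrt k\ln^{3/2}k$ and $E=E(b)$, and let
\begin{equation}\label{eq:XY}
X=x^{E},\qquad Y=(yX)^{E},\qquad W_0=Y .
\end{equation}
From now on the test words are the $T=k^4$ words
\begin{equation}\label{eq:tests}
X^jY^{j'},\qquad 1\le j,j'\le k^2 .
\end{equation}

By Lemma 1, each of $X$ and $Y$ permutes its own image, and its cycles are
fixed points or have length greater than $b$. We call the latter cycles
\textit{long}. Since $Y$ ends with $X$, we have $I_0=QY\subseteq QX$. So
every state $s\in I_0$ lies on a cycle of $X$ and on a cycle of $Y$.

\textbf{Definition 3:} Let $s\in I_0$. If the $X$-cycle of $s$ is long,
that cycle is the \textit{type} of $s$. If $s$ is fixed by $X$ and its
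$Y$-cycle is long, that $Y$-cycle is the type of $s$. If $s$ is fixed by
both $X$ and $Y$, it is a \textit{sink} and has no type. Cycles of $X$ and
cycles of $Y$ are regarded as different types.

There are at most $2k/b$ types. Every $W_i$ is a product of copies of $X$
and $Y$, so every sink belongs to every $I_i$.

States of the same type are distributed almost identically by a uniformly
random test word. To express this, we attach a probability measure $\mu_A$
on $Q$ to each type $A$. If $A$ is a $Y$-cycle, $\mu_A$ is uniform on $A$.
If $A$ is an $X$-cycle, $\mu_A$ is the law of $s'Y^{j'}$, where $s'$ is
uniform on $A$ and $j'$ is independent and uniform on $\{1,\ldots,k^2\}$.

A uniform integer in $\{1,\ldots,k^2\}$ has each residue modulo $|A|$ with
probability within $k^{-2}$ of $1/|A|$. Applying a further map does not
increase $\ell^1$ distance. Therefore, if $s$ has type $A$ and $t$ is a
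uniformly random test word,
\begin{equation}\label{eq:close}
\sum_{s''\in Q}\bigl|\Pr(st=s'')-\mu_A(\{s''\})\bigr|
\le\frac{|A|}{k^2}\le\frac1k .
\end{equation}

Let $n_A(i)$ be the number of states of type $A$ in $I_i$. It is
nonincreasing in $i$. For $C\subseteq Q$, let $z(C)$ be the number of
sinks in $C$, and define the \textit{weight}
\begin{equation}\label{eq:weight}
w_i(C)=z(C)+\sum_An_A(i)\,\mu_A(C).
\end{equation}
The next lemma says that, when the drop is small, the fibres have weights
close to $1$.

\textbf{Lemma 5.} For every $i\ge0$,
\begin{equation}
\sum_{C\in\K_i}|w_i(C)-1|\le2D_i+1 .
\end{equation}

\textit{Proof:} For a test word $t$, let $h_t(C)$ be the number of
$s\in I_i$ with $st\in C$. Since $|I_i|=|\K_i|$, the integers $h_t(C)-1$,
$C\in\K_i$, sum to zero. The negative ones equal $-1$, and by Lemma 4
there are at most $D_i$ of them. Thus
\[
\sum_{C\in\K_i}|h_t(C)-1|\le2D_i .
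\]
By the triangle inequality, the same bound holds with $h_t$ replaced by
its average $\bar h$ over all test words. A sink contributes equally to
$\bar h$ and to $w_i$. Summing \eqref{eq:close} over the other states of
$I_i$ gives $\sum_{C\in\K_i}|\bar h(C)-w_i(C)|\le1$. $\square$

\subsection{The Requirement that the Drop Vanish Early}

When a state leaves the image, all the fibres reached by its type lose
weight. Most of these fibres cannot recover the weight, since only a few
fibres merge in each round. The following lemma uses this to show that a
run of comparable drops must deplete some type.

\textbf{Lemma 6.} Let $i<i'$ with $D_i,D_{i'}\ge1$, and suppose that
\begin{equation}\label{eq:window}
\Delta:=\rho_i-\rho_{i'}\ \ge\ 6(D_i+D_{i'}).
\end{equation}
Then some type $A$ has $n_A(i)\ge1$ and $n_A(i')\le\frac45n_A(i)$.

\textit{Proof:} Put $\Delta_A=n_A(i)-n_A(i')\ge0$. No sink leaves the
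image, so $\sum_A\Delta_A=\Delta$. By Lemma 5, the total deviation of the
fibre weights from $1$ is at most $3D_i$ in round $i$, and at most
$3D_{i'}$ in round $i'$.

Let $F$ be the union of those members of $\K_i$ that are not members of
$\K_{i'}$. Merging $q\ge2$ fibres into one lowers the number of fibres by
$q-1\ge q/2$. So $F$ consists of at most $2\Delta$ members of $\K_i$, and
\begin{equation}\label{eq:upper}
\sum_An_A(i)\,\mu_A(F)\le w_i(F)\le2\Delta+3D_i\le\tfrac52\Delta .
\end{equation}

The set $Q\setminus F$ is the union of the fibres common to $\K_i$ and
$\K_{i'}$. By \eqref{eq:weight} and \eqref{eq:window},
\[
\sum_A\Delta_A\,\mu_A(Q\setminus F)
=\sum_{C\in\K_i\cap\K_{i'}}\bigl(w_i(C)-w_{i'}(C)\bigr)
\le3D_i+3D_{i'}\le\tfrac12\Delta .
\]
Each $\mu_A$ is a probability measure, so
\begin{equation}\label{eq:lower}
\sum_A\Delta_A\,\mu_A(F)\ge\tfrac12\Delta>0 .
\end{equation}
If every type with $\Delta_A>0$ had $\Delta_A<n_A(i)/5$, then
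\eqref{eq:upper} would make the sum in \eqref{eq:lower} smaller than
$\Delta/2$. Hence some type has $\Delta_A>0$ and
$\Delta_A\ge n_A(i)/5$. $\square$

\textbf{Lemma 7.} In every $k$-state automaton $D_R=0$, where
\begin{equation}
R=\Bigl\lceil25\,(1+\log_2k)\Bigl(1+\frac{2k}{b}
\bigl(1+\log_{5/4}k\bigr)\Bigr)\Bigr\rceil
=O\Bigl(\frac kb\ln^2k\Bigr).
\end{equation}

\textit{Proof:} Fix an integer $e$ with $0\le e\le\log_2k$. List in
increasing order the rounds whose drop lies in $[2^e,2^{e+1})$. Cut this
list into consecutive groups of $25$, leaving at most $24$ rounds over.

Let $i$ and $i'$ be the first and last rounds of a group. Then
\[
\rho_i-\rho_{i'}=\sum_{i\le l<i'}D_l\ge24\cdot2^e\ge6(D_i+D_{i'}).
\]
By Lemma 6, some positive count $n_A$ is multiplied by at most $4/5$
between rounds $i$ and $i'$. The intervals $[i,i']$ of different groups
are disjoint. Each $n_A$ is a nonincreasing integer between $0$ and $k$,
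so this happens to it for at most $1+\log_{5/4}k$ groups. Hence there are
at most $(2k/b)(1+\log_{5/4}k)$ groups.

Summing over $e$ shows that at most $R$ rounds have a positive drop. By
Lemma 4 these rounds form an initial segment of $0,1,2,\ldots$, so
$D_R=0$. $\square$

This gives the reduction to permutation automata.

\textbf{Theorem 2.} For every large $k$ there are binary words $W,G,H$ of
length at most $\exp(O(\sqrt k\ln^{3/2}k))$ with the following properties.
Neither of $G$ and $H$ is a prefix of the other. In every $k$-state
automaton, both $G$ and $H$ permute the image of $W$.

\textit{Proof:} Take
\begin{equation}
W=W_R,\qquad G=XYW,\qquad H=X^2YW .
\end{equation}
Both $XY$ and $X^2Y$ are test words, so $G$ and $H$ permute $QW$ by Lemmas
4 and 7. The word $G$ begins with $x^Ey$ and $H$ begins with $x^{2E}y$, so
neither is a prefix of the other.

Every test word has length at most $2k^2|Y|\le2k^2|W_i|$. By
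\eqref{eq:rec},
\[
|W_{i+1}|\le(k^4+1+2k^6)\,|W_i|\le k^7|W_i| .
\]
Since $|Y|=E(E+1)$, Lemma 1 gives
\[
\ln|W|\le7R\ln k+O(b)=O\Bigl(\frac kb\ln^3k+b\Bigr)
=O(\sqrt k\ln^{3/2}k).
\]
Finally, $|G|\le|H|\le4|W|$. $\square$

Combining the two constructions yields the main result.

\textbf{Theorem 3.} The semigroup $T_k$ has an identity whose two words
have the same length, at most $\exp((1+o(1))k/\ln k)$. Consequently, for
every $\eta>0$ and every sufficiently large $n$, there are two distinct
binary words of length exactly $n$ that no deterministic automaton with at
most $(1-\eta)\ln n\ln\ln n$ states separates. In particular,
\eqref{eq:main} holds.

\textit{Proof:} Let $u,v$ be the identity of Theorem 1. Let $u(G,H)$ and
$v(G,H)$ be obtained by replacing $x$ with $G$ and $y$ with $H$, and put
\begin{equation}
U=W\,u(G,H),\qquad V=W\,v(G,H).
\end{equation}
Neither of $G,H$ is a prefix of the other, so the substitution is
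injective and $U\ne V$. The words $u$ and $v$ contain each letter equally
often, so $|U|=|V|$. By Theorems 1 and 2, this length is at most
$\exp((1+o(1))k/\ln k)$.

Let $s$ be any state of a $k$-state automaton. Then $sW$ lies in $QW$, a
set of at most $k$ states that $G$ and $H$ permute. Theorem 1 applies to
these two permutations and gives $sU=sV$.

For the second statement we may assume $\eta<1$. Take
$k=\lfloor(1-\eta)\ln n\ln\ln n\rfloor$. Then
$k/\ln k=(1-\eta+o(1))\ln n$, so $|U|\le n$ for large $n$. Appending the
same $n-|U|$ letters to $U$ and $V$ gives the required words. $\square$

\textit{Remark 1:} The substitution of Theorem 2 turns any identity of
$S_k$ into an identity of $T_k$. Thus the lengths of the shortest
identities of $S_k$ and $T_k$ differ by a factor of at most
$\exp(O(\sqrt k\ln^{3/2}k))$. The length in Theorem 3 is determined, to
leading order in the exponent, by the permutation case.

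\section{Numerical Example}

We illustrate Section \ref{sc:perm} with $k=7$. The orders of the elements
of $S_7$ are $1,2,3,4,5,6,7,10,12$, and each divides one of
$a_1=7$, $a_2=10$, $a_3=12$. Definition 2 gives $c_1=\alpha^6$ and
$c_2=\beta^9\alpha^4\alpha^9$. With adjacent blocks merged for display,
\begin{equation}
\begin{array}{ll}
u_1=\alpha^7\beta, & v_1=\beta\alpha^7,\vspace{0.1cm}\\
u_2=\alpha^7\beta^{10}\alpha^{13}\beta\alpha^7,\qquad &
v_2=\beta\alpha^7\beta^9\alpha^{20}\beta .
\end{array}
\end{equation}
When $\alpha^7=\beta^7=1$, both $u_2$ and $v_2$ reduce to
$\beta^3\alpha^6\beta$. When $\alpha^{10}=\beta^{10}=1$, both reduce to
$\beta\alpha^7$. The second doubling has therefore added the exponent $10$
and kept the exponent $7$.

The word $u_2$ has nine blocks and length $38$, so $c_3$ has length
$9\cdot12-38=70$. Hence $u_3$ and $v_3$ have length $146$. Substituting
$\alpha=xy$ and $\beta=yx$ gives an identity of $S_7$ of length $292$,
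whereas $\mathrm{lcm}(1,\ldots,7)=420$. The example only shows the
mechanism. Our bounds are asymptotic, and we claim no improvement for
small $k$.

\section{Conclusions}

A logarithmic number of states is not always enough to separate two binary
words: some pairs of length $n$ need $(1-o(1))\ln n\ln\ln n$ states. For
permutation automata, a Prouhet-Thue-Morse arrangement lets the exponents
be treated one at a time, at a constant factor in length for each. For
arbitrary automata, a weighting of the fibres shows that a substitution of
length $\exp(O(\sqrt k\ln^{3/2}k))$ is enough to reach the permutation
case. We have not determined the order of growth of $\Sep(n)$, and a wide
gap remains between \eqref{eq:main} and the upper bound of \cite{Chase}.
By Remark 1, a shorter identity of $S_k$ would carry over to $T_k$, down
to length $\exp(O(\sqrt k\ln^{3/2}k))$.

\end{document}
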